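\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bs}{\backslash}
\newcommand{\bq}{\mathbf q}
\newcommand{\ve}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Primitive rational points on horospheres of arbitrary parabolic type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marklof conjectured, and Einsiedler, Mozes, Shah and Shapira proved, a joint equidistribution law for the primitive rational points of a single denominator on certain abelian horospheres in the space of lattices. We establish such a law, with a power saving, for every simply connected, almost simple, isotropic group over $\Q$ and every proper rational parabolic subgroup. The horospheres may be nilmanifolds of any step, and the limit measure is read off from the Dynkin diagram. For self-opposite parabolic subgroups the saving is independent of the group. The proof replaces bounds for Kloosterman sums by an elementary inequality for unitary representations of $\SL_2(\Z/Q\Z)$.
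\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup}\label{ss:setup}
Let $G\subset\SL_m$ be a connected, simply connected semisimple group over $\Q$ which is $\Q$-almost simple and $\Q$-isotropic. Fix a maximal $\Q$-split torus $S$, and choose the embedding so that $S$ is diagonal. An algebraic subgroup $F$ and its group of real points are denoted by the same letter, and $F(\Z)=F\cap\SL_m(\Z)$. Put $\Gamma=G(\Z)$ and $A=S(\R)^\circ$. By the \emph{Chevalley case} we mean that $G$ is split and $G\subset\SL_m$ comes from a closed embedding of the Chevalley group scheme over $\Z$, with $S$ its standard torus.

Let $\Phi$ be the root system of $(G,S)$ and $\Delta$ a set of simple roots. Let $w\in G(\Q)$ represent the longest element of the Weyl group, and write $\alpha^*=-w\alpha$ for the opposition involution of $\Delta$. For $I\subset\Delta$, let $M_I$ be the standard Levi subgroup with simple roots $\Delta\setminus I$, and let $P_I=M_IN_I$ and $P_I^-=M_IN_I^-$ be the standard parabolic subgroup and its opposite.

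Fix a nonempty set $J\subset\Delta$, and abbreviate $M_J,N_J,P_J^-$ to $M,N,P^-$. The nilmanifold
\[
\cN=N(\Z)\bs N
\]
sits in $\Gamma\bs G$ as a closed horosphere. A \emph{denominator} is a tuple $\bq=(q_\alpha)_{\alpha\in J}$ of integers $q_\alpha\geq2$. We put
\[
q=\min_{\alpha\in J}q_\alpha,\qquad |\bq|=\prod_{\alpha\in J}q_\alpha ,\qquad J_p=\{\alpha\in J: p\mid q_\alpha\}.
\]
Let $t\in A$ be defined by $\alpha(t)=q_\alpha$ for $\alpha\in J$ and $\alpha(t)=1$ for $\alpha\in\Delta\setminus J$. The \emph{rational points of denominator $\bq$} are the elements of the finite set
\[
N(\Z)\bs t^{-1}N(\Z)t\subset\cN .
\]
We always assume that $|\bq|$ is coprime to a fixed integer $q_0$, specified in Section~\ref{ss:good}. In the Chevalley case $q_0=1$. The point $u=t^{-1}nt$, with $n\in N(\Z)$, is called \emph{primitive} if $n$ is in general position modulo each prime $p$ dividing $|\bq|$, in the sense that
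\begin{equation}\label{e:prim}
n \bmod p\ \in\ P^-_{J_p}(\F_p)\,w\,P^-(\F_p).
\end{equation}
This does not depend on the choice of $n$ (Lemma~\ref{l:cells}). Let $\cR_\bq\subset\cN$ be the set of primitive points. If $J$ is a single node and $G=\SL_m$, these are the rectangular matrices $q^{-1}R$ with $R$ of full rank modulo every prime factor of $q$.

Next we describe the translate of $\cR_\bq$ to be studied and the space in which it lies. Let $\Delta_1$ be the union of those connected components of the Dynkin diagram of $\Delta\setminus J$ which meet $J^*$, and let
\[
J'=\{\alpha\in J:\ \alpha\in J^*\text{ or $\alpha$ is adjacent to }\Delta_1\}.
\]
Let $L$ be the product of the $\Q$-simple factors of $[M,M]$ which correspond to the components of $\Delta_1$. Define
\[
V=N_{J'}^-,\qquad H=LV\subset P^-,\qquad \cH=\Gamma\bs\Gamma H .
\]
Then $\cH\cong H(\Z)\bs H$ is a closed orbit of finite volume. Let $t^*=w^{-1}t^{-1}w$, so that $\alpha(t^*)=\alpha^*(t)$. Let $s$ be the element of $A\cap L$ with $\alpha(s)=\alpha(t^*)$ for all $\alpha\in\Delta_1$, and set
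\begin{equation}\label{e:D}
b=t^*s^{-1},\qquad D(\bq)=(tb)^{-1}.
\end{equation}
The element $D(\bq)$ centralizes $M$, and right translation by it expands $\cN$.

The simplest situation is $J=J^*$. It includes all minimal parabolic subgroups, and all parabolic subgroups when $-1$ lies in the Weyl group. In that situation $L$ is trivial, $H=N_J^-$ and $D(\bq)=(tt^*)^{-1}$.

\subsection{Informal statement of the main result}
The horospheres $\cN D(\bq)$ fill out $\Gamma\bs G$ as $q\to\infty$. Their primitive points do not: we will see that $\Gamma uD(\bq)\in\cH$ for each $u\in\cR_\bq$. Our theorem says that this is the only constraint. The translated points become uniformly distributed in $\cH$, and the position of a point after translation is asymptotically independent of its position before. In other words, the averages
\[
\cA_\bq(f)=\frac1{\#\cR_\bq}\sum_{u\in\cR_\bq}f\bigl(u,\Gamma uD(\bq)\bigr)
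\]
approach the integral of $f$ over $\cN\times\cH$. No averaging over the denominator is needed.

\subsection{Formal statement of the main result}
All homogeneous spaces carry their invariant probability measures. For a function $f$ on a quotient of a Lie group by a lattice on the left, let $S_k(f)$ be the largest supremum norm of a derivative of $f$ of order at most $k$, formed from a fixed basis of left-invariant vector fields. Implied constants may depend on $G\subset\SL_m$, on the fixed choices attached to it, and on $\ve$.

\begin{theorem}\label{t:main}
There exist $k\geq1$ and $\delta>0$, depending only on $G\subset\SL_m$, with the following property. Let $\emptyset\neq J\subset\Delta$, and let $\bq$ be a denominator with $\gcd(|\bq|,q_0)=1$. Then $\cR_\bq$ is nonempty, $\Gamma uD(\bq)\in\cH$ for all $u\in\cR_\bq$, and
\begin{equation}\label{e:main}
\cA_\bq(f)=\int_{\cN\times\cH}f+O\bigl(S_k(f)\,|\bq|^{\ve}q^{-\delta}\bigr)
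\end{equation}
for all $\ve>0$ and all $f\in C^k(\cN\times\cH)$ with $S_k(f)<\infty$. When $J=J^*$, the estimate holds with $\delta=1/17$.
\end{theorem}

The error is a negative power of $q$ as soon as the $q_\alpha$ are bounded by a fixed power of their minimum. The $q_\alpha$ need not have any common factor.

\subsection{Discussion of the result and layout of the proof}
The question originates in Marklof's work on Frobenius numbers \cite{Ma}, which treats the horospheres $(\R/\Z)^{m-1}$ in the space of lattices on average over the denominator. Einsiedler, Mozes, Shah and Shapira \cite{EMSS} removed the average, as Marklof had conjectured, and covered all maximal parabolic subgroups of $\SL_m$. Rates were then found by Lee and Marklof \cite{LM} for $m=3$, by El-Baz, Huang and Lee \cite{EHL} for $(\R/\Z)^{m-1}$, and by El-Baz, Lee and Str\"ombergsson \cite{ELS} in the full setting of \cite{EMSS}. For related results on modular and Hilbert modular surfaces, see Einsiedler, Luethi and Shah \cite{ELSh} and Luethi \cite{Lu}.

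In all these works the horosphere is a torus. As far as we know, Theorem~\ref{t:main} is the first result of this kind for non-abelian horospheres, even without a rate and even for the upper triangular group in $\SL_3$. For maximal parabolic subgroups of $\SL_m$ it gives a new proof of the theorem of \cite{EMSS} with a power saving. The exponents of \cite{ELS} are better in that case, and we have not tried to optimize ours.

The earlier methods do not carry over directly. The argument of \cite{EMSS} applies measure rigidity, starting from the invariance of the point set under $M(\Z)$. For a Borel subgroup of a split group, $M(\Z)$ is finite. The effective proofs for $\SL_m$ expand the test function in Fourier series and arrive at classical or matrix Kloosterman sums. On a nilmanifold the corresponding sums have bracket polynomials in their phases, as Corollary~\ref{c:heis} below illustrates.

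We work instead inside the finite Hecke orbit $X=\Gamma\bs\Gamma t^{-1}\Gamma$, on which a congruence quotient of $\Gamma$ acts. In Section~\ref{s:points} we identify $\cR_\bq$ with the intersection of two large cells of $X$. This turns $\cA_\bq(f_1\otimes f_2)$ into an inner product $\langle\phi,\psi\rangle$ in $L^2(X)$. The vertical Fourier expansion of Section~\ref{s:fourier} splits $\phi$ into exact eigenvectors of positive root subgroups, while $\psi$ is almost invariant under the root subgroups of $V$. Proposition~\ref{p:key} controls such an inner product using one copy of $\SL_2$ at a time, so the nilpotent structure never has to be written in coordinates. The main term comes from Hecke points in $L(\Z)\bs L$.

Hecke points in the Levi factor also supply the main term in \cite{LM,EHL,ELS}. Proposition~\ref{p:key} combines van der Corput's inequality with the high multiplicity argument of Sarnak and Xue \cite{SX} and Gowers \cite{Go}. Growth in $\SL_2$ was used to show that a residue and its inverse are independent at small scales by Moshchevitin, Murphy and Shkredov \cite{MMS}.

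\subsection{A consequence of the main theorem}
The smallest non-abelian case can be stated in elementary terms. A bar denotes the inverse modulo $q^2$, taken in $[0,q^2)$.

\begin{corollary}\label{c:heis}
Let $q\geq2$. Let $x,y,z$ run over the integers with $0\leq x,y<q$, $0\leq z<q^2$ and $\gcd(z(xy-z),q)=1$, and put
\[
\xi=\frac{y\,\overline{(xy-z)}}{q},\qquad \eta=\frac{x\bar z}{q}.
\]
Then the points
\[
\Bigl(\frac xq,\ \frac yq,\ \frac z{q^2},\ \xi,\ \eta,\ \frac{\bar z}{q^2}-\lfloor\eta\rfloor\,\xi\Bigr)\bmod 1
\]
have discrepancy $O(q^{-c})$ in $[0,1)^6$, for an absolute constant $c>0$.
\end{corollary}

This is proved in Section~\ref{s:ex}. There we also show by an example that $H$ need not contain the unipotent radical of $P^-$, in contrast with the case of maximal parabolic subgroups.

\section{The primitive rational points}\label{s:points}

\subsection{Roots}
Put $\Delta_2=\Delta\setminus(\Delta_1\cup J')$. By the definitions, $\Delta_2$ is disjoint from $J^*$, and no node of $\Delta_2$ is adjacent to $\Delta_1$. The simple roots of $M_{J'}$ are $\Delta_1\sqcup\Delta_2$. Hence $L$ is normal in $M_{J'}$, and the root groups of the roots spanned by $\Delta_2$ commute with $L$ and with $t^*$.

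\begin{lemma}\label{l:roots}
We have $\alpha(b)=1$ for $\alpha\in\Delta\setminus J'$. There is a constant $0<\kappa\leq1$, depending only on $\Phi$ and $J$, such that $\alpha(b)\geq q^{\kappa}$ for $\alpha\in J'$. If $J=J^*$ we may take $\kappa=1$.
\end{lemma}

\begin{proof}
Write $\log s=\sum_{\beta\in\Delta_1}c_\beta\beta^\vee$. We have $\alpha(s)\geq1$ on $\Delta_1$, and each component of $\Delta_1$ has a node with $\alpha(s)\geq q$. The inverse Cartan matrix of a connected diagram has positive entries, so $c_\beta\gg\log q$ for every $\beta\in\Delta_1$. Now
\[
\log\alpha(b)=\log\alpha(t^*)-\sum_{\beta\in\Delta_1}c_\beta\,\alpha(\beta^\vee).
\]
This vanishes on $\Delta_1$ by the choice of $s$, and every term vanishes on $\Delta_2$. For $\alpha\in J'$ all contributions are nonnegative, and at least one is $\gg\log q$. If $J=J^*$ then $b=t^*$.
\end{proof}

In particular $b$ commutes with $L$, and for $v$ in a fixed compact subset of $V$,
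\begin{equation}\label{e:contract}
\operatorname{dist}(bvb^{-1},1)\ll q^{-\kappa}.
\end{equation}

Choose a rational basis $X_1,\dots,X_r$ of the Lie algebra of $N$, with $X_i$ in the root space of a root $\beta_i$. We list first a basis $X_1,\dots,X_{r'}$ for $N_{J'}$, by decreasing height, and then the other vectors, again by decreasing height. Then $N_{(i)}=\exp(\R X_1+\dots+\R X_i)$ is a rational normal subgroup of $N$, and $[N,N_{(i)}]\subset N_{(i-1)}$. For $i>r'$, the root $\beta_i$ is a root of $M_{J'}$ whose support meets $J$, so it is spanned by $\Delta_2$. In the same way, choose a rational basis $Y_1,\dots,Y_{r'}$ of root vectors for $V$ such that each $V_{(j)}=\exp(\R Y_1+\dots+\R Y_j)$ is normal in $V$.

Write $u_+(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $u_-(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. By the graded Jacobson--Morozov theorem, there are $\Q$-homomorphisms $\rho_i,\rho_j':\SL_2\to G$ with
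\[
\rho_i(u_+(x))=\exp(xX_i),\qquad \rho'_j(u_-(x))=\exp(xY_j),
\]
each of which maps the Lie algebras of $u_+$ and $u_-$ into opposite root spaces. Fix an integer $e_0\geq1$ such that all of them send $u_+(e_0)$ and $u_-(e_0)$ into $\Gamma$.

\subsection{Good primes}\label{ss:good}
Subgroups of $\SL_m$ are given integral structures by taking Zariski closures. Call a prime $p$ \emph{good} if the following conditions hold for every nonempty $J$.
\begin{enumerate}
\item[(G1)] $G$ and $L$ are semisimple group schemes over $\Z_p$, and $w\in G(\Z_p)$.
\item[(G2)] $N(\F_p)$ meets $P^-(\F_p)wP^-(\F_p)$.
\item[(G3)] $M_{J'}(\Z_p)=M_{J'\cup J^*}(\Z_p)\,L(\Z_p)$.
\item[(G4)] $p\nmid e_0$, all $\rho_i$ and $\rho'_j$ are defined over $\Z_p$, and $V_{(j)}(\Z_p)=\exp(\Z_pY_j)V_{(j-1)}(\Z_p)$ for all $j$.
\end{enumerate}
Under (G1), the groups $P_I^-$ and $N_I$ are smooth over $\Z_p$, and $P_I^-\times N_I\to G$ is an open immersion \cite[Section 2.1]{CGP}. Thus $P_I^-(\Z_p)N_I(\Z_p)$ is the full preimage of a subset of $G(\F_p)$ of density $1-O(1/p)$. The same holds in $L$. Since $w^{-1}Nw\subset P^-$, we also have
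\begin{equation}\label{e:bigcell}
P^-Nw\subset P^-wP^-
\end{equation}
on points over $\Z_p$ or $\F_p$.

Almost all primes are good. For (G1) and (G4) this follows by spreading out. Condition (G2) holds once $P^-N$ and $P^-Nw$ both have density greater than $1/2$ in $G(\F_p)$. The homomorphism $M_{J'\cup J^*}\to M_{J'}/L$ is surjective because $\Delta_2\cap J^*=\emptyset$. Its kernel is a Levi subgroup of $L$ and so is connected. Therefore (G3) follows for large $p$ from Lang's theorem and Hensel's lemma. We let $q_0$ be the product of the primes that are not good.

In the Chevalley case we take $w$, $X_i$ and $Y_j$ from a Chevalley basis, and $e_0=1$. Then every prime is good. Indeed, (G1) and (G4) are standard, and (G3) holds because $M_{J'}(\Z_p)$ is generated by $S(\Z_p)$ and root groups. For (G2), multiply the simple root elements $x_\alpha(1)$ along a reduced word for $w$. The product lies in $P_\Delta^-wP_\Delta^-$ and in $MN$, and its $N$-component is the required element.

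\subsection{Two cells in a Hecke orbit}
Let $\chi_1,\dots,\chi_m$ be the diagonal entries of $S$. Conjugation by $a\in A$ multiplies the $(i,j)$ entry of a matrix by $\chi_i(a)/\chi_j(a)$. Unless this entry vanishes identically on $G$, the character $\chi_i/\chi_j$ lies in the root lattice. For $a=t$ or $a=t^*$ the factor is therefore rational, and is a unit at every prime not dividing $|\bq|$. Let $Q=|\bq|^{O(1)}$ be a power of $|\bq|$ divisible by the numerators and denominators of all these factors.

It follows that
\[
X=\Gamma\bs\Gamma t^{-1}\Gamma\subset\Gamma\bs G
\]
is finite, and that the principal congruence subgroup of level $Q$ acts trivially on it from the right. For a subgroup $F$ of $G$, write $F_K=\prod_{p\mid Q}F(\Z_p)$, and put $K=G_K$. By strong approximation \cite[Chapter 7]{PR}, $F(\Z)$ is dense in $F_K$ for $F=G,L,N,V$. So the action of $\Gamma$ extends to a transitive action of $K$ on $X$, which factors through $G(\Z/Q\Z)$. The point $x_0=\Gamma t^{-1}$ has stabilizer $K_0=\{g\in K:t^{-1}gt\in K\}$. Set
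\[
x_1=x_0w,\qquad C=x_0N_K,\qquad C^-=x_1P^-_K,\qquad \omega=\frac{\#(C\cap C^-)}{\#X},
\]
where $w$ is regarded as an element of $K$.

\begin{lemma}\label{l:cells}
The map $u\mapsto\Gamma ut^{-1}$ is a bijection from the rational points of denominator $\bq$ onto $C$. It maps $\cR_\bq$ onto $C\cap C^-$. Moreover $\omega\gg|\bq|^{-\ve}$.
\end{lemma}

\begin{proof}
For $u=t^{-1}nt$ we have $\Gamma ut^{-1}=x_0n$. This gives the bijection, since $\Gamma\cap N=N(\Z)$. The point $x_0n$ lies in $C^-$ exactly when $n\in K_0wP^-_K$.

Let $K_{0,p}$ be the component of $K_0$ at a prime $p\mid Q$. The group $P^-_{J_p}$ is cut out in $G$ by the vanishing of the entries for which $p$ divides the numerator of $\chi_i(t)/\chi_j(t)$. Hence $K_{0,p}$ contains $P^-_{J_p}(\Z_p)$ and reduces onto $P^-_{J_p}(\F_p)$. By \eqref{e:bigcell}, the double coset $K_{0,p}wP^-(\Z_p)$ contains all elements congruent to $w$ modulo $p$. The kernel of reduction is normal, so this double coset is the full preimage of the set in \eqref{e:prim}. This proves the second assertion.

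Finally, $\omega$ is the Haar measure of $K_0N_K\cap K_0wP_K^-$, which is a product over the primes $p\mid Q$. The factor at $p$ is at least the density of $P^-N\cap P^-wP^-$ in $G(\F_p)$. This density is $1-O(1/p)$, and it is positive by (G2). The factors are thus bounded away from zero, and the divisor bound gives $\omega\gg|\bq|^{-\ve}$.
\end{proof}

\begin{lemma}\label{l:opposite}
\begin{enumerate}
\item We have $x_1=\Gamma t^*$ and $C^-=x_1L(\Z)V(\Z)$. For $\ell\in L(\Z)$ and $v\in V(\Z)$,
\begin{equation}\label{e:land}
x_1\ell v\,b^{-1}=\Gamma\,s\ell\,(bvb^{-1})\in\cH .
\end{equation}
\item Every $V(\Z)$-orbit in $C^-$ has the same size and the same number of points in $C$.
\item For $i>r'$, the element $\exp(e_0X_i)$ preserves each $V(\Z)$-orbit in $C^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The diagonal matrix $t^*t=w^{-1}(t^{-1}wt)$ is rational. Its entries are units at the primes not dividing $Q$, because the root lattice has finite index in the character lattice of $S$. Choose $\gamma\in\Gamma$ with $\gamma\equiv w\bmod Q$, so that $x_1=\Gamma t^{-1}\gamma$. We have
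\[
t^{-1}\gamma(t^*)^{-1}=(t^{-1}\gamma t)(t^*t)^{-1}=t^{-1}(\gamma w^{-1})t\cdot w .
\]
The middle expression is integral at $p\nmid Q$, and the last one is integral at $p\mid Q$. So this matrix lies in $\Gamma$, and $x_1=\Gamma t^*$.

The group $(M_{J'\cup J^*})_K$ commutes with $t^*$ and therefore fixes $x_1$. By (G3), $x_1(P^-_{J'})_K=x_1L_KV_K$. Since $LV\subset P^-\subset P^-_{J'}$, this orbit equals $C^-$. Strong approximation lets us replace $L_K,V_K$ by $L(\Z),V(\Z)$. Formula \eqref{e:land} holds because $t^*=sb$ and $b$ commutes with $L$.

(2) The group $M_K$ fixes $x_0$ and normalizes $N_K$, so it preserves $C$. Its subgroup $L(\Z)$ permutes the $V(\Z)$-orbits in $C^-$ transitively, by (1).

(3) This element of $\Gamma$ commutes with $t^*$ and with $L$, and it normalizes $V(\Z)$.
\end{proof}

Since $\Gamma uD(\bq)=(\Gamma ut^{-1})b^{-1}$, the two lemmas prove the assertions of Theorem~\ref{t:main} that precede \eqref{e:main}.

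\section{Fourier analysis on the nilmanifold}\label{s:fourier}

We use the decomposition into vertical characters, as in \cite{GT}. Write $e(x)=e^{2\pi ix}$.

\begin{lemma}\label{l:fourier}
Every $f\in C^2(\cN)$ can be written as
\[
f=\int_\cN f+\sum_{i=1}^r\sum_{h\in\Z\setminus\{0\}}f_{i,h},
\]
where $f_{i,h}$ is right $N_{(i-1)}$-invariant, $\|f_{i,h}\|_\infty\ll h^{-2}S_2(f)$, and
\[
f_{i,h}\bigl(u\exp(xe_0X_i)\bigr)=e(hx)f_{i,h}(u)\qquad(u\in\cN,\ x\in\R).
\]
\end{lemma}

\begin{proof}
The orbits of $N_{(i)}$ in $\cN$ are compact. Let $E_i$ be the operator that averages over them. It commutes with right translations, since $N_{(i)}$ is normal. We have $E_0f=f$ and $E_rf=\int f$.

The element $\exp(e_0X_i)$ belongs to $N(\Z)$ and is central modulo $N_{(i-1)}$. Hence $x\mapsto E_{i-1}f(u\exp(xe_0X_i))$ has period one. Let $f_{i,h}(u)$ be its $h$th Fourier coefficient. The coefficient at $h=0$ is $E_if(u)$, so $E_{i-1}f-E_if=\sum_{h\neq0}f_{i,h}$. Two integrations by parts give the bound, and summing over $i$ gives the expansion.
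\end{proof}

\section{Effective equidistribution of Hecke points}\label{s:hecke}

Let $\Gamma_L=L(\Z)$ and $Z=\Gamma_L\bs\Gamma_Ls\Gamma_L$. Conjugation by $s$ agrees on $L$ with conjugation by $t^*$. So $Z$ is finite, and $\Gamma_L$ acts on it through $L(\Z/Q\Z)$. In this section $\delta>0$ and $k\geq1$ denote constants depending only on $G\subset\SL_m$, whose values may change from line to line.

\begin{proposition}\label{p:hecke}
For $f\in C^k(\Gamma_L\bs L)$,
\[
\avg_Zf=\int_{\Gamma_L\bs L}f+O\bigl(S_k(f)|\bq|^\ve q^{-\delta}\bigr).
\]
\end{proposition}

Results of this type are due to Clozel, Oh and Ullmo \cite{COU}. We include a proof because $s$ is in general rational only in the adjoint group.

The group $L$ is simply connected and all its $\Q$-simple factors are isotropic. We need two standard consequences of the spectral gap for its congruence quotients \cite{BS,Cl}. The first is mixing with a polynomial rate \cite[Section 3]{KM}:
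\begin{equation}\label{e:mix}
\int f_1(yg)f_2(y)\,dy=\int f_1\int f_2+O\bigl(\|g\|_*^{-\delta}S_k(f_1)S_k(f_2)\bigr),
\end{equation}
where $\|g\|_*$ is the smallest of the norms of $\operatorname{Ad}g$ on the $\Q$-simple factors. The second is property $(\tau)$ (see \cite[Section 4.3]{Lub}). It provides a finitely supported probability measure $\mu$ on $\Gamma_L$ and a number $\theta<1$ such that $\mu$ acts with norm at most $\theta$ on the functions of mean zero on every congruence quotient of $\Gamma_L$.

\begin{proof}[Proof of Proposition \ref{p:hecke}]
We may assume that $L$ is nontrivial, $\int f=0$ and $S_k(f)\leq1$. Let $W=L\cap N^-_{J^*}$ and $R=L\cap P_{J^*}$. Then $W$ meets every $\Q$-simple factor of $L$ nontrivially, and $\|s\|_*\gg q$.

\emph{Step 1: the closed horosphere.} Let $\mathcal W=\Gamma_L\bs\Gamma_LWs$. We claim that
\begin{equation}\label{e:horo}
\int_{\mathcal W}F=\int_{\Gamma_L\bs L}F+O\bigl(S_k(F)q^{-\delta}\bigr).
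\end{equation}
This is Margulis's thickening argument. Spread the measure on the compact orbit $\Gamma_L\bs\Gamma_LW$ by a smooth bump function on the $\varrho$-ball of $R$. The result is a probability density on $\Gamma_L\bs L$ whose norm $S_k$ is $\varrho^{-O(1)}$. The map $g\mapsto s^{-1}gs$ does not expand $R$, so the integral of $F(\,\cdot\,s)$ changes by $O(\varrho S_1(F))$. Now apply \eqref{e:mix}, taking $\varrho$ to be a small negative power of $q$.

\emph{Step 2: the large cell.} Let $Z_0=\Gamma_L\bs\Gamma_LsW(\Z)\subset Z$. We pass from $\mathcal W$ to $Z_0$ by a device of Venkatesh \cite{Ve}. Fix $z\in W(\Z)$ which is central in $W$ and has nontrivial projection to each $\Q$-simple factor of $L$. For an integer $T\geq1$ put
\[
F(y)=\frac1T\sum_{j=1}^Tf(yz^j).
\]
Then $\avg_{Z_0}F=\avg_{Z_0}f$ and $S_k(|F|^2)\ll T^{O(1)}$, and \eqref{e:mix} gives $\int|F|^2\ll T^{-\delta}$. As $z$ is central in $W$, the function $F$ is Lipschitz along $W$ uniformly in $T$.

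The measure on $\mathcal W$ is the law of $yg$, where $y$ is uniform in $Z_0$ and $g$ is uniform in a fixed fundamental domain for $W(\Z)\bs W$. We choose this domain to contain a neighbourhood of the identity. Restricting $g$ to a small ball of radius $\varrho$ and using \eqref{e:horo}, we obtain
\[
\avg_{Z_0}|F|^2\ll\varrho^2+\varrho^{-\dim W}\int_{\mathcal W}|F|^2
\ll\varrho^2+\varrho^{-\dim W}\bigl(T^{-\delta}+T^{O(1)}q^{-\delta}\bigr).
\]
Take $T$ to be a small power of $q$, and $\varrho^{-1}$ a small power of $T$. This shows that, for every $f$ of mean zero,
\begin{equation}\label{e:Z0}
\avg_{Z_0}f\ll S_k(f)q^{-\delta}.
\end{equation}

\emph{Step 3: the whole orbit.} The stabilizer of $\Gamma_Ls$ in $L_K$ contains $R_K$. So $\#Z_0/\#Z$ is at least the measure of $R_KW_K$ in $L_K$, which is $\gg|\bq|^{-\ve}$. Put $f_n(y)=\sum_\gamma\mu^{*n}(\gamma)f(y\gamma)$. Then $S_k(f_n)\ll B^n$ for some constant $B>1$. By property $(\tau)$, the function $f_n$ differs from the constant $\avg_Zf$ by at most $\theta^n$ in the normalized $L^2$ norm on $Z$. Hence, by \eqref{e:Z0},
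\[
\avg_Zf=\avg_{Z_0}f_n+O(|\bq|^\ve\theta^n)\ll B^nq^{-\delta}+|\bq|^\ve\theta^n .
\]
It remains to take $n$ to be a small multiple of $\log q$.
\end{proof}

\begin{corollary}\label{c:marginal}
For $f\in C^k(\cH)$,
\[
\avg_{x\in C^-}f(xb^{-1})=\int_\cH f+O\bigl(S_k(f)|\bq|^\ve q^{-\delta}\bigr).
\]
If $J=J^*$, the error is $O(S_1(f)q^{-1})$.
\end{corollary}

\begin{proof}
Since $S$ is diagonal, the Levi component of an integral matrix in $H$ is integral. Thus $H(\Z)=L(\Z)V(\Z)$, and
\[
f_V(\Gamma_Lg)=\int_{V(\Z)\bs V}f(\Gamma vg)\,dv
\]
defines a function on $\Gamma_L\bs L$ with the same integral as $f$. It satisfies $S_k(f_V)\ll S_k(f)$.

Let $\Lambda=bV(\Z)b^{-1}$. By \eqref{e:land}, the translates by $b^{-1}$ of the $V(\Z)$-orbits in $C^-$ are the finite sets $y\Lambda$, with $y=\Gamma s\ell$ and $\ell\in\Gamma_L$. The invariant measure on the compact orbit $yV$ is the law of $y'v$, where $y'$ is uniform in $y\Lambda$ and $v$ is uniform in a fundamental domain for $\Lambda\bs V$. By \eqref{e:contract}, this domain can be chosen within distance $O(q^{-\kappa})$ of the identity. Therefore
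\[
\avg_{y\Lambda}f=f_V(\Gamma_Ls\ell)+O\bigl(S_1(f)q^{-\kappa}\bigr).
\]
Average over $\ell$ modulo $Q$ and apply Proposition~\ref{p:hecke}. If $J=J^*$, then $L$ is trivial and $\kappa=1$.
\end{proof}

\section{Unitary representations of $\SL_2(\Z/Q\Z)$}\label{s:key}

In this section $Q$ is any positive integer, $\tau(Q)$ is its number of divisors, and implied constants depend only on $\ve$. Let $U_+$ and $U_-$ be the cyclic subgroups of $\SL_2(\Z/Q\Z)$ generated by $u_+(1)$ and $u_-(1)$.

\begin{lemma}\label{l:irred}
Let $\pi$ be an irreducible unitary representation of $\SL_2(\Z/Q\Z)$ of dimension $d$.
\begin{enumerate}
\item Each eigenvalue of $\pi(u_+(1))$ or $\pi(u_-(1))$ has order $\ll dQ^\ve$.
\item Let $g\in\SL_2(\Z)$ have lower left entry $h\neq0$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto an eigenspace of $U_+$ and an eigenspace of $gU_+g^{-1}$. Then
\[
\|\Pi\Pi'\|\leq|h|\,\bigl(\tau(Q)/d\bigr)^{1/4}.
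\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\zeta$ be an eigenvalue of order $n$, so that $n\mid Q$. Conjugating by diagonal matrices shows that $\zeta^{a^2}$ is an eigenvalue for each unit $a$ modulo $Q$. There are $\gg nQ^{-\ve}$ distinct numbers of this form.

(2) Each projection is an average over a cyclic group against a character. Hence $\Pi\Pi'\Pi=\sum_\gamma\nu(\gamma)\pi(\gamma)$, where $|\nu|$ is bounded by the probability distribution of
\[
u_+(x)\,gu_+(y)g^{-1}\,u_+(z)
\]
for uniform $x,y,z\in\Z/Q\Z$. We count the pairs of triples $(x,y,z)$, $(x',y',z')$ which give the same matrix.

The lower left entry of the matrix is $-h^2y$. So, given $(x,y,z)$, there are at most $h^2$ choices of $y'$. The upper left entry then determines $h^2yx'$, which leaves at most $\gcd(h^2y,Q)\leq h^2\gcd(y,Q)$ choices of $x'$. After that $z'$ is determined. Since $\sum_{y\bmod Q}\gcd(y,Q)\leq Q\tau(Q)$, the number of pairs is at most $h^4Q^3\tau(Q)$. Thus $\sum_\gamma|\nu(\gamma)|^2\leq h^4\tau(Q)Q^{-3}$.

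The group has at most $Q^3$ elements, so Plancherel's formula gives
\[
d\,\|\Pi\Pi'\Pi\|_{\mathrm{HS}}^2\leq h^4\tau(Q).
\]
Finally, $\|\Pi\Pi'\|^2=\|\Pi\Pi'\Pi\|\leq\|\Pi\Pi'\Pi\|_{\mathrm{HS}}$.
\end{proof}

The next proposition says that, when tested against an eigenvector of $U_+$, an almost $U_-$-invariant vector behaves like an invariant one. The almost invariant vector itself may be far from every invariant vector.

\begin{proposition}\label{p:key}
Let $\pi$ be a finite-dimensional unitary representation of $\SL_2(\Z/Q\Z)$, and let $\phi,\psi$ be vectors of norm at most one. Assume that $U_+$ acts on $\phi$ by a character of order $n$. Assume also that $\|\pi(v)\psi-\psi\|\leq\eta$ for some generator $v$ of $U_-$, where $0<\eta\leq1$. Let $\psi^\natural$ be the projection of $\psi$ onto the $U_-$-invariant vectors. Then
\begin{align}
\langle\phi,\psi\rangle&=\langle\phi,\psi^\natural\rangle+O\bigl(Q^\ve\eta^{1/17}\bigr),\label{e:key1}\\
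\langle\phi,\psi^\natural\rangle&\ll Q^\ve n^{-1/4}.\label{e:key2}
\end{align}
\end{proposition}

\begin{proof}
After composing $\pi$ with conjugation by an invertible diagonal matrix, we may assume that $v=u_-(1)$. Put $D=\eta^{-16/17}$. Write $\phi=\phi_0+\phi_1$ and $\psi=\psi_0+\psi_1$, where the index $0$ refers to the sum of the irreducible constituents of dimension less than $D$, and the index $1$ to its orthogonal complement. The hypotheses on $\phi$ and $\psi$ pass to both components.

On the first subspace, every eigenvalue of $\pi(v)$ other than $1$ is at distance $\gg D^{-1}Q^{-\ve}$ from $1$, by Lemma~\ref{l:irred}(1). Therefore
\[
\|\psi_0-\psi_0^\natural\|\ll DQ^\ve\eta=Q^\ve\eta^{1/17}.
\]

On the second subspace, put $T=\lceil D^{1/8}\rceil$ and $\widetilde\phi=T^{-1}\sum_{j=1}^T\pi(v^{-j})\phi_1$. Then
\[
\langle\phi_1,\psi_1\rangle=\langle\widetilde\phi,\psi_1\rangle+O(T\eta).
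\]
The vector $\pi(v^h)\phi_1$ lies in an eigenspace of $v^hU_+v^{-h}$. Applying Lemma~\ref{l:irred}(2) in each constituent, for $0<|h|<T$, we get
\[
\|\widetilde\phi\|^2\leq T^{-1}+T\bigl(\tau(Q)/D\bigr)^{1/4}\ll Q^\ve D^{-1/8}.
\]
It follows that $\langle\phi_1,\psi_1\rangle\ll Q^\ve D^{-1/16}+T\eta\ll Q^\ve\eta^{1/17}$. The same argument applies to $\psi_1^\natural$ in place of $\psi_1$. This proves \eqref{e:key1}.

By Lemma~\ref{l:irred}(1), the vector $\phi$ lies in a sum of constituents of dimension $\gg nQ^{-\ve}$. The group $U_-$ is conjugate to $U_+$ by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. So \eqref{e:key2} follows from Lemma~\ref{l:irred}(2) with $h=1$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Reduction to inner products}
Expand $f$ in its first variable in Laplace eigenfunctions of the compact manifold $\cN$. Given $k$, this yields $f=\sum_a f_{1,a}\otimes f_{2,a}$ with $\sum_aS_2(f_{1,a})S_k(f_{2,a})\ll S_{k'}(f)$, for $k'$ large enough. It is therefore enough to treat
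\[
f=f_1\otimes f_2,\qquad S_2(f_1)\leq1,\quad S_k(f_2)\leq1,
\]
with $f_2$ real-valued.

Give $X$ its uniform probability measure, and let $K$ act on $L^2(X)$ by $(\pi(g)\phi)(x)=\phi(xg)$. By (G4), each $\pi\circ\rho_i$ and each $\pi\circ\rho_j'$ is a unitary representation of $\SL_2(\Z/Q\Z)$. The elements $u_\pm(e_0)$ generate $U_\pm$.

Let $f_{i,h}$ be the components of $f_1$ from Lemma~\ref{l:fourier}. Define functions on $X$ by
\[
\phi_{i,h}(\Gamma ut^{-1})=f_{i,h}(u)\quad\text{on }C,\qquad\psi(x)=f_2(xb^{-1})\quad\text{on }C^-,
\]
extended by zero outside $C$ and $C^-$ respectively. By Lemma~\ref{l:cells},
\begin{equation}\label{e:split}
\omega\,\cA_\bq(f)=\Bigl(\int_\cN f_1\Bigr)\langle1_C,\psi\rangle+\mathcal E_1+\mathcal E_2,
\end{equation}
where
\[
\mathcal E_1=\sum_{i\leq r'}\sum_{h\neq0}\langle\phi_{i,h},\psi\rangle,\qquad
\mathcal E_2=\sum_{i>r'}\sum_{h\neq0}\langle\phi_{i,h},\psi\rangle .
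\]

We have $\|\phi_{i,h}\|\ll h^{-2}$. Since $t^{-1}\exp(e_0X_i)t=\exp(e_0X_i/\beta_i(t))$,
\begin{equation}\label{e:eigen}
\pi(\exp(e_0X_i))\phi_{i,h}=e\bigl(h/\beta_i(t)\bigr)\phi_{i,h}.
\end{equation}
Here $\beta_i(t)$ is an integer which is at least $q$, so the eigenvalue has order at least $q/|h|$. On the other side, $C^-$ is $V(\Z)$-invariant and $xvb^{-1}=xb^{-1}(bvb^{-1})$. Thus \eqref{e:contract} gives, for each fixed $v\in V(\Z)$,
\begin{equation}\label{e:almost}
\|\pi(v)\psi-\psi\|\ll q^{-\kappa}.
\end{equation}

Let $\Psi$ be the projection of $\psi$ onto the $V_K$-invariant functions. It is obtained by averaging $\psi$ over each $V(\Z)$-orbit.

\begin{lemma}\label{l:replace}
If $\phi\in L^2(X)$ is invariant under $N_{J'}(\Z)$, then
\[
\langle\phi,\psi\rangle=\langle\phi,\Psi\rangle+O\bigl(\|\phi\|\,|\bq|^\ve q^{-\kappa/17}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\psi_j$ be the projection of $\psi$ onto the $(V_{(j)})_K$-invariant functions, so that $\psi_0=\psi$ and $\psi_{r'}=\Psi$. As $V_{(j)}$ is normal in $V$, this projection commutes with $\pi(V_K)$. So \eqref{e:almost} holds for every $\psi_j$.

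Consider the representation $\pi\circ\rho_j'$. The element $\rho_j'(u_+(e_0))$ lies in $N_{J'}(\Z)$, so $U_+$ fixes $\phi$. The element $\rho_j'(u_-(e_0))$ lies in $V(\Z)$, so it moves $\psi_{j-1}$ by $O(q^{-\kappa})$. By (G4), $\psi_{j-1}^\natural=\psi_j$. Hence \eqref{e:key1} gives
\[
\langle\phi,\psi_{j-1}\rangle=\langle\phi,\psi_j\rangle+O\bigl(\|\phi\|\,|\bq|^\ve q^{-\kappa/17}\bigr).
\]
Now sum over $j=1,\dots,r'$.
\end{proof}

\subsection{The main term}
The function $1_C$ is $N(\Z)$-invariant, so Lemma~\ref{l:replace} applies to it. By Lemma~\ref{l:opposite}(2),
\[
\langle1_C,\Psi\rangle=\omega\avg_{C^-}\psi .
\]
Corollary~\ref{c:marginal} now gives
\begin{equation}\label{e:mainterm}
\langle1_C,\psi\rangle=\omega\int_\cH f_2+O\bigl(|\bq|^\ve(q^{-\kappa/17}+q^{-\delta})\bigr).
\end{equation}
If $J=J^*$, the term $q^{-\delta}$ can be replaced by $q^{-1}$.

\subsection{The error term $\mathcal E_1$}
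Let $i\leq r'$. Then $-\beta_i$ is a root of $V$, so $\rho_i(u_-(e_0))\in V(\Z)$. By \eqref{e:eigen} and \eqref{e:almost}, Proposition~\ref{p:key} applies to $\phi_{i,h}$ and $\psi$ in the representation $\pi\circ\rho_i$. Combining \eqref{e:key1} and \eqref{e:key2}, we find
\begin{equation}\label{e:E1}
\mathcal E_1\ll|\bq|^\ve\sum_{h\geq1}h^{-2}\bigl(q^{-\kappa/17}+(h/q)^{1/4}\bigr)\ll|\bq|^\ve q^{-\kappa/17}.
\end{equation}

\subsection{The error term $\mathcal E_2$}
Let $i>r'$. Then $N_{(i-1)}\supset N_{J'}$, so Lemma~\ref{l:replace} applies to $\phi_{i,h}$. By Lemma~\ref{l:opposite}(3), the function $\Psi$ is fixed by $\exp(e_0X_i)$. For $0<|h|<q$ the eigenvalue in \eqref{e:eigen} is different from $1$, and hence $\langle\phi_{i,h},\Psi\rangle=0$. Bounding the remaining terms trivially, we obtain
\begin{equation}\label{e:E2}
\mathcal E_2\ll|\bq|^\ve q^{-\kappa/17}+\sum_{h\geq q}h^{-2}\ll|\bq|^\ve q^{-\kappa/17}.
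\end{equation}

Insert \eqref{e:mainterm}, \eqref{e:E1} and \eqref{e:E2} into \eqref{e:split}, and divide by $\omega\gg|\bq|^{-\ve}$. This proves \eqref{e:main}, after renaming $\ve$, $\delta$ and $k$. When $J=J^*$ we have $\kappa=1$, and the exponent is $1/17$. The proof of Theorem~\ref{t:main} is complete.\hfill$\square$

\section{An application and two examples}\label{s:ex}

In this section $G=\SL_m$, with its usual simple roots $\alpha_1,\dots,\alpha_{m-1}$. We identify $\Gamma g$ with the lattice spanned by the rows of $g$.

\subsection{Application: the Heisenberg horosphere}

\begin{proof}[Proof of Corollary \ref{c:heis}]
Take $m=3$, $J=\Delta$ and $\bq=(q,q)$. Then $t=t^*=\diag(q,1,q^{-1})$ and $D(\bq)=\diag(q^{-2},1,q^2)$, and $H$ is the lower triangular unipotent group. The rational points are represented exactly once by
\[
u=\begin{pmatrix}1&x/q&z/q^2\\0&1&y/q\\0&0&1\end{pmatrix},\qquad 0\leq x,y<q,\quad0\leq z<q^2 .
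\]
Condition \eqref{e:prim} says that the upper right minors $z$ and $xy-z$ of $tut^{-1}$ are coprime to $q$.

The rows of $uD(\bq)$ are $r_1=(q^{-2},x/q,z)$, $r_2=(0,1,yq)$ and $r_3=(0,0,q^2)$. Put $a=y\,\overline{(xy-z)}=q\xi$. The following combinations have integer coefficients:
\begin{align*}
q^2r_1-xq\,r_2+(xy-z)r_3&=(1,0,0),\\
aq\,r_1+(1-ax)r_2+q^{-1}\bigl(a(xy-z)-y\bigr)r_3&=(\xi,1,0),\\
\bar z\,r_1-q^{-2}(z\bar z-1)r_3&=(\bar z/q^2,\eta,1).
\end{align*}
The three vectors on the right have determinant one, so they form a basis of the lattice. Subtracting $\lfloor\eta\rfloor$ times the second from the third, and then reducing by the first, we get
\[
\Gamma uD(\bq)=\Gamma\begin{pmatrix}1&0&0\\ \{\xi\}&1&0\\ \{\bar z/q^2-\lfloor\eta\rfloor\xi\}&\{\eta\}&1\end{pmatrix}.
\]
The six numbers in the corollary are therefore the coordinates of $(u,\Gamma uD(\bq))$ in the fundamental domain $[0,1)^6$ for $\cN\times\cH$. In these coordinates the invariant measure is Lebesgue measure.

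The indicator function of a box lies between two smooth functions on $\cN\times\cH$ whose integrals differ by $O(\varrho)$ and whose norms $S_k$ are $O(\varrho^{-k})$, uniformly in the box. Apply Theorem~\ref{t:main} with $\varrho$ a small negative power of $q$.
\end{proof}

\subsection{Maximal parabolic subgroups}
Let $m=d+n$ with $1\leq n\leq d$, and let $J=\{\alpha_d\}$, so that $J^*=\{\alpha_n\}$. The primitive points are the matrices $q^{-1}R$, where $R$ is a $d\times n$ matrix of rank $n$ modulo each prime factor of $q$. Formula \eqref{e:D} gives $D(q)=\diag(q^{-n/d}I_d,\,qI_n)$. We have $V=N_J^-$, and $L$ is the upper left block $\SL_d$ if $n<d$ and is trivial if $n=d$. This recovers the limit measure found in \cite{EMSS}.

\subsection{A smaller limit measure}
Let $m=4$, $J=\{\alpha_1,\alpha_2\}$ and $\bq=(q,q)$. Then $J^*=\{\alpha_2,\alpha_3\}$, $\Delta_1=\{\alpha_3\}$ and $J'=\{\alpha_2\}$. Consequently
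\[
D(\bq)=\diag(q^{-2},q^{-1},q^{3/2},q^{3/2}),\qquad
H=\left\{\begin{pmatrix}I_2&0\\Y&g\end{pmatrix}:\ Y\in\mathrm M_2(\R),\ g\in\SL_2(\R)\right\}.
\]
Although $D(\bq)$ expands the horosphere in the direction of $\alpha_1$, the root group of $-\alpha_1$ is not contained in $H$. Each translated lattice meets the plane spanned by the first two coordinate vectors in exactly $\Z^2$. By Theorem~\ref{t:main}, the lattices equidistribute subject to this one condition, independently of their starting points on the five-dimensional nilmanifold $\cN$.

\end{document}
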